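\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Eb}{\overline{\mathbb E}}
\newcommand{\I}{\mathcal I}
\newcommand{\Ib}{\overline{\mathcal I}}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[1]{\par\smallskip\noindent$\boxed{#1}$\ }

\title{An entropy approach to the depinning of \\ elastic fronts in weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the leading term of the depinning threshold for an elastic front on $\Z^d$, with elasticity of order $2s\le d$, in a centered random force of small amplitude $\eps$ whose covariance $\Delta$ has a cusp at the origin. The threshold is asymptotic to $|\Delta'(0^+)|\,\eps^2G(\eps^2)$, where $G$ is the diagonal of the resolvent of the elastic operator. For a crack front or a contact line this equals $\frac2\pi|\Delta'(0^+)|\,\eps^2\log(1/\eps)$ to leading order. We also prove that, on the same scale, the mean velocity obeys the law of dry friction. The proof replaces the rough force by a smooth predictor and decouples the front from the medium by means of a relative entropy estimate.
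\end{abstract}

\section{Introduction}

This paper concerns the force needed to drive an elastic front through a weakly disordered medium. Given a load $F\ge0$, an amplitude $\eps\in(0,1)$, and independent copies $f_x$ of a stationary centered random function $f:\R\to\R$, the height $u_x(t)$ of the front above $x\in\Z^d$ solves
\begin{equation}\label{eq:main}
\dot u_x=\big[F-(Lu)_x+\eps f_x(u_x)\big]_+,\qquad u_x(0)=0 .
\end{equation}
Here $L$ is an elastic operator of order $2s$, with $s\in(0,1]$, such as the fractional power $(-\Delta_{\Z^d})^s$ of the lattice Laplacian. The case $s=1$ is the quenched Edwards--Wilkinson model. The case $d=1$, $s=\frac12$ describes crack fronts \cite{GR} and contact lines \cite{JdG}. The positive part expresses irreversibility, and it acts only at sites that have not yet moved.

A \emph{barrier} is a function $b:\Z^d\to[0,\infty)$ such that
\begin{equation}\label{eq:barrier}
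(Lb)_x\ge F+\eps f_x(b_x)\qquad\forall x\in\Z^d .
\end{equation}
The front stays bounded at each site if there is a barrier, and tends to infinity otherwise. The load $F_c$ that separates the two cases is the \emph{depinning threshold}. For a crack, it is the amount by which the effective toughness exceeds the mean toughness.

Let $\Delta(h)=\E f(h)f(0)$, let $p_\tau$ be the diagonal of $e^{-\tau L}$, and let $G(m)=\int_0^\infty e^{-m\tau}p_\tau\,d\tau$. A formal expansion around a flat front that moves with velocity $v$ gives
\begin{equation}\label{eq:formal}
F=v-\eps^2\int_0^\infty\Delta'(v\tau)\,p_\tau\,d\tau+\cdots;
\end{equation}
see \cite{CGL,LNST}. Letting $v\downarrow0$ suggests that $F_c\approx\kappa\eps^2G(0)$, where $\kappa=-\Delta'(0^+)$. The main difficulty is that the expansion does not hold uniformly as $v\downarrow0$. Near the threshold the front moves by avalanches and selects one of many metastable states, so that it is strongly correlated with the medium. For a crack, in addition, $G(0)=\infty$.

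Let us review what is known. Pinning by fields of obstacles was proved in \cite{DDS} for $s=1$, and in \cite{DST} for $d=1$ and $s\in[\frac12,1)$. Forces with zero mean are treated in \cite{DJS} for $d=s=1$. Depinning and positive speed under large loads are studied in \cite{BT,CDL,DS}. For dilute obstacles, the scaling of the threshold is obtained up to constants in \cite{CDO}.

For weak disorder, the dimensional argument of Larkin and Ovchinnikov \cite{LO} predicts $F_c\approx\eps^{4s/(4s-d)}$ when $d<4s$. Perturbative and numerical results for cracks are given in \cite{DLR}. In \cite{FL,FLRT}, the Kac--Rice formula is used to derive upper bounds on $F_c$ for smooth Gaussian disorder, and \cite{FLRT} points out how difficult it is to predict its value. We are not aware of a rigorous evaluation of the leading term of $F_c$ for any $d\ge2s$.

In this work we solve this problem, for all $d\ge2s$, for a class of forces with $\kappa>0$. The class contains the Ornstein--Uhlenbeck process as well as bounded non-Gaussian examples. We prove that
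\begin{equation}\label{eq:result}
F_c=(\kappa+o(1))\,\eps^2G(\eps^2),\qquad v=(F-F_c)_++o\big(F+\eps^2G(\eps^2)\big)
\end{equation}
as $\eps\downarrow0$. Thus the prediction drawn from \eqref{eq:formal} is correct when $d>2s$. When $d=2s$, the threshold exceeds the Larkin--Ovchinnikov value $\eps^2$ by a logarithm, whose coefficient we determine.

The proof has two ingredients. First, a monotone front does not see the medium ahead of it. This allows us to replace $f$, inside expectations, by a smooth field. Second, a suitably blurred copy of the front carries little information about the medium, and so the two can be treated as independent up to a controlled error. Bounding the bias of an adaptive choice by relative entropy is an idea from statistics \cite{Catoni,RZ,XR}. Here the noise is adapted to $L$, and the equation itself closes the estimate.

The paper is organized as follows. Section~\ref{sec:model} contains the assumptions, the construction of the solution and the smooth predictors. The decoupling estimate is proved in section~\ref{sec:dec}. In section~\ref{sec:force} we compute the mean force that the medium exerts on the front. In section~\ref{sec:main} we derive \eqref{eq:result} and the explicit constants.

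\section{The model and its solution}\label{sec:model}

Throughout, $X\lesssim Y$ and $X=O(Y)$ mean $X\le CY$ and $|X|\le CY$, respectively. Unless stated otherwise, $C$ depends only on the data $J$, $\rho$ and $\Lambda$ introduced below.

\subsection{The elastic operator}

Let $J:\Z^d\to[0,\infty)$ be even and summable, with $J_0=0$, and set $\bar J=\sum_yJ_y$. We define $L$ and its symbol by
\[
(Lv)_x=\sum_yJ_y(v_x-v_{x+y}),\qquad \lambda(k)=\sum_yJ_y(1-\cos k\cdot y).
\]
We assume that
\begin{equation}\label{eq:L}
|k|^{2s}\lesssim\lambda(k)\lesssim|k|^{2s}\ \text{ on }[-\pi,\pi]^d,\qquad 0<s\le1,\qquad d\ge2s .
\end{equation}
In particular, the support of $J$ generates $\Z^d$. With averages taken over $[-\pi,\pi]^d$, we put
\[
G(m)=\fint\frac{dk}{\lambda+m},\quad B(m)=\fint\frac{dk}{(\lambda+m)^2},\quad \beta(m)=\fint\log\Big(1+\frac{m^2}{\lambda^2}\Big)dk,
\]
and we abbreviate $g=G(\eps^2)$. Note that $g\ge G(1)>0$.

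\begin{lemma}[slow variation]\label{le:slow}
For $0<m\le1$ we have $m^2\lesssim m^2B(m)\le\beta(m)$. If $M\ge1/G(1)$ is fixed and $m=M\eps^2g$, then $m\ge\eps^2$ and, as $\eps\downarrow0$,
\[
m\to0,\qquad G(m)/g\to1,\qquad \beta(m)/(\eps^2g^2)\to0 .
\]
\end{lemma}
\begin{proof}
The first assertion follows from the boundedness of $\lambda$ and $y/(1+y)\le\log(1+y)$. If $d>2s$, then $1/\lambda$ is integrable and $g\to G(0)<\infty$. Since $\log(1+y^2)\le y$, dominated convergence gives $\beta(m)/m\to0$.

If $d=2s$, then $g$ is comparable to $\log(1/\eps)$ for small $\eps$, and scaling gives $\beta(m)\lesssim m$. Hence $\beta(m)/(\eps^2g^2)\lesssim M/g$, and $0\le g-G(m)=\int_{\eps^2}^mB\lesssim\log(Mg)$.
\end{proof}

\subsection{The random force}\label{sub:force}

Let $W$ be a continuous process indexed by $\R$, with stationary increments, $W(0)=0$ and $\E W(1)^2=1$. Let $\mathcal F_h$ be generated by its increments on $(-\infty,h]$. We assume that, for each $h_0$, the process $(W(h)-W(h_0))_{h\ge h_0}$ is an $\mathcal F_h$-martingale with $d\langle W\rangle\le\Lambda\,dh$. Given a Schwartz function $\rho$ on $\R$, the force is
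\begin{equation}\label{eq:f}
f(h)=\int_{-\infty}^h\rho(h-z)\,dW(z)=\int_{-\infty}^h\rho'(h-z)\big(W(z)-W(h)\big)\,dz .
\end{equation}
It is stationary, centered, continuous and adapted. For $h\ge0$ its covariance is $\Delta(h)=\int_0^\infty\rho(h+z)\rho(z)\,dz$, whence
\begin{equation}\label{eq:kappa}
\kappa=-\Delta'(0^+)=-\int_0^\infty\rho'\rho=\tfrac12\rho(0)^2 .
\end{equation}
The medium is a family $\omega=(W_x)_{x\in\Z^d}$ of independent copies of $W$, and $f_x$ is obtained from $W_x$ by \eqref{eq:f}.

\begin{remark}[examples]
Let $\rho(z)=\sqrt2e^{-z}$ for $z\ge0$, so that $\Delta(h)=e^{-|h|}$ and $\kappa=1$. If $W$ is a Brownian motion, then $f$ is the Ornstein--Uhlenbeck process. By It\^o's formula, the bounded force $f=\sqrt2\cos X$ has the form \eqref{eq:f} with the same $\rho$ and $\Lambda=2$, if $X$ is a stationary Brownian motion on the circle with $d\langle X\rangle=2\,dh$.
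\end{remark}

For any Schwartz function $\varrho$ we also define the two-sided field
\begin{equation}\label{eq:frho}
f^\varrho(h)=\int_\R\varrho(h-z)\,dW(z)=\int_\R\varrho'(h-z)\big(W(z)-W(h)\big)\,dz .
\end{equation}
It is smooth, and $(f^\varrho)'=f^{\varrho'}$. The It\^o isometry and the exponential supermartingale give
\begin{gather}
\E f^{\varrho_1}(h_1)f^{\varrho_2}(h_2)=C_{\varrho_1,\varrho_2}(h_1-h_2),\qquad C_{\varrho_1,\varrho_2}(h)=\int_\R\varrho_1(h+z)\varrho_2(z)\,dz,\label{eq:cov}\\
\E\exp\big(\xi f^\varrho(h)\big)\le\exp\big(\tfrac12\Lambda\xi^2\|\varrho\|_{L^2}^2\big)\qquad\forall\xi\in\R.\label{eq:subg}
\end{gather}
By Doob's inequality, $\sup_z|W(z)|/(1+|z|)$ has moments of all orders, and hence so does $\sup_{[0,1]}|f|$. Stationarity and a union bound give the same for $\sup_h(|f(h)|-|h|)$, and likewise for $f^\varrho$. This justifies the interchanges of integrals below.

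\subsection{The minimal solution}

We will need a confined version of \eqref{eq:main}. For constants $\mu\ge0$ and $a\le0$, consider
\begin{equation}\label{eq:conf}
\dot u_x=[q_x]_+,\qquad q_x=F-(Lu)_x-\mu u_x+\eps f_x(u_x),\qquad u_x(0)=a .
\end{equation}
Since $f$ need not be Lipschitz, we work with the minimal solution. It is monotone in the sense of the no-passing rule of \cite{Mid}. Let $\mathcal G^x_h$ be generated by the increments of $W_x$ on $(-\infty,h]$ and by all $W_y$ with $y\ne x$.

\begin{lemma}[minimal solution]\label{le:min}
Problem \eqref{eq:conf} has a minimal solution $u$. It is a measurable, translation equivariant function of $\omega$. It is nondecreasing in $t$ and $F$, it lies below every barrier, and $u_0(t)$ has moments of all orders. With $\phi_x=f_x(u_x)$, it satisfies
\begin{gather}
\dot u+(L+\mu)u=F+\eps\phi+r,\label{eq:lin}\\
0\le r_x(t)\le\big[\mu a-F-\eps f_x(a)\big]_+\mathbf 1_{\{u_x(t)=a\}} .\label{eq:r}
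\end{gather}
Moreover, for each $x$ and $t$, the height $u_x(t)$ is a stopping time for $(\mathcal G^x_h)_h$, and the whole configuration $u(t)$ is $\mathcal G^x_{u_x(t)}$-measurable.
\end{lemma}
\begin{proof}
We proceed in three steps.

\step1 \emph{Construction.} A scalar equation whose right-hand side is continuous and grows at most linearly has a minimal solution. This solution is monotone in the right-hand side and in the initial value \cite[Chapter III]{Har}. It is also measurable, being the limit of solutions to Lipschitz approximations from below.

Set $u^{(0)}\equiv a$, and let $u^{(j+1)}_x$ be the minimal solution of
\[
\dot h=\Big[F+\sum_yJ_yu^{(j)}_{x+y}(t)-(\bar J+\mu)h+\eps f_x(h)\Big]_+,\qquad h(0)=a .
\]
By induction, the iterates increase with $j$ and $F$, and they lie below every solution of \eqref{eq:conf} and every barrier. We have $|f_x(h)|\le X_x+|h|$, where $X_x$ has all moments. Gronwall's lemma therefore bounds each moment of $u^{(j)}_0(t)$ uniformly in $j$. Dominated convergence in the integral form of the equation shows that the limit solves \eqref{eq:conf}.

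\step2 \emph{The residual.} Put $r_x=[-q_x]_+$, which gives \eqref{eq:lin}. On an interval where $q_x<0$, the height $u_x$ is constant, and so $q_x$ is nondecreasing. Hence $q_x(t)<0$ implies $q_x<0$ on $[0,t]$, and thus $u_x(t)=a$. At such a site $(Lu)_x\le0$, and \eqref{eq:r} follows.

\step3 \emph{Stopping property.} Consider two media whose forces differ only at the site $x$ and above the height $h$. Suppose that, in one of them, the minimal solution of the scalar problem at $x$ is at most $h$ on $[0,t]$. Then it also solves the other scalar problem, and by minimality the two minimal solutions agree on $[0,t]$.

By induction on $j$, if $u_x(t)\le h$ in one medium, then all iterates agree on $[0,t]$ at all sites. Apply this to $f_x$ and $f_x(\min\{\cdot,h\})$. It follows that $\{u_x(t)\le h\}$ and $u(t)\mathbf 1_{\{u_x(t)\le h\}}$ are $\mathcal G^x_h$-measurable.
\end{proof}

\begin{proposition}[dichotomy]\label{pr:dich}
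Let $\mu=a=0$ and $F\ge0$. Either a barrier exists almost surely and $u(t)$ increases to the least one, or almost surely $u_x(t)\to\infty$ for every $x$.
\end{proposition}
\begin{proof}
Let $b=\lim_{t\to\infty}u(t)$ and suppose that $b_x<\infty$. Then $q_x(t)$ has a limit in $(-\infty,\infty]$. This limit is nonpositive because $\int_0^\infty[q_x]_+\,dt<\infty$. Hence $\sum_yJ_yb_{x+y}<\infty$ and \eqref{eq:barrier} holds at $x$. Since the support of $J$ generates $\Z^d$, the function $b$ is finite everywhere and is a barrier. It is the least one by Lemma~\ref{le:min}. This event is translation invariant, so its probability is $0$ or $1$.
\end{proof}

In the first case we call the load $F$ \emph{pinned}. Any smaller load is then pinned as well, and we define
\[
F_c(\eps)=\inf\{F\ge0: F\text{ is not pinned}\}.
\]
Condition \eqref{eq:barrier} does not involve the positive part in \eqref{eq:main}. Thus this is the usual notion of pinning by nonnegative stationary supersolutions \cite{DDS,DST}.

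\subsection{Smooth predictors}

The field $f^\rho$ differs from $f$ only through the part of the medium that the front has not yet reached.

\begin{lemma}[prediction]\label{le:pred}
Let $\varrho$ be a Schwartz function with $\varrho=\rho$ on $[0,\infty)$. Fix $t$, and set $\zeta_x=f_x^\varrho(u_x(t))-\phi_x(t)$. Then
\[
\E\zeta_x=0,\qquad \E\zeta_x^2\le\Lambda\|\varrho\|^2_{L^2(-\infty,0)},\qquad \E\zeta_x\phi_y(t)=0\ \ \forall y,\qquad \E\zeta_x\zeta_y=0\ \ \forall y\ne x .
\]
\end{lemma}
\begin{proof}
Let $S=u_x(t)$. By Lemma~\ref{le:min} and optional stopping, $\widetilde W(z)=W_x(S+z)-W_x(S)$ is a $\mathcal G^x_{S+z}$-martingale with $d\langle\widetilde W\rangle\le\Lambda\,dz$. Formulas \eqref{eq:f} and \eqref{eq:frho} give $\zeta_x=\int_0^\infty\varrho(-z)\,d\widetilde W(z)$. This yields the variance bound and $\E[\zeta_x\,|\,\mathcal G^x_S]=0$. Finally, every $\phi_y(t)$, and every $\zeta_y$ with $y\neq x$, is $\mathcal G^x_S$-measurable.
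\end{proof}

\section{Decoupling}\label{sec:dec}

In this section we quantify how much a field evaluated on a random configuration can differ from the same field evaluated on an independent one. The equation plays no role here.

\subsection{Information of a configuration}

Let $\mathbb T=\{0,\dots,N-1\}^d$, regarded as a torus with $n=N^d$ sites, and let $\langle v,w\rangle=n^{-1}\sum_{x\in\mathbb T}v_xw_x$. We denote by $L_N$ the action of $L$ on periodic functions. Its eigenvalues are $\lambda_k=\lambda(k)$, with $k\in2\pi\mathbb T/N$. We write $\hat v_k$ for the coefficients of $v$ in a real eigenbasis that is orthonormal for $n\langle\cdot,\cdot\rangle$.

Every function $A$ of $L_N$ has a constant diagonal $A_{00}$, and $\|A\|$ denotes its operator norm. Given $m>0$, we set
\[
K=(L_N+m)^{-1},\qquad G_N=K_{00},\qquad B_N=(K^2)_{00}.
\]
A \emph{configuration} is a measurable map $v:\omega\mapsto v(\omega)\in\R^{\mathbb T}$ with moments of all orders. We write $f^\varrho(v)=(f_x^\varrho(v_x))_{x\in\mathbb T}$ and define
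\begin{equation}\label{eq:info}
\I(v)=\frac1{2n}\sum_k\log\big(1+G_N(\lambda_k+m)\Var\hat v_k\big).
\end{equation}
This is the classical Gaussian channel bound for the information, per site, in a copy of $v$ blurred by noise with covariance $K/G_N$.

\subsection{The decoupling estimate}

We use two known results. The first is the Donsker--Varadhan inequality
\begin{equation}\label{eq:DV}
\E_{\mathsf P}X\le H(\mathsf P|\mathsf Q)+\log\E_{\mathsf Q}e^X,
\end{equation}
where $H$ is the relative entropy.

The second is the exponential form of the Hanson--Wright inequality \cite[proof of Theorem 1.1]{RV}. Let $\xi$ have independent centered coordinates with $\E e^{z\xi_x}\le e^{\sigma^2z^2/2}$ for all $z\in\R$, and let $A$ be symmetric. Then, with absolute constants $c$ and $C$,
\begin{equation}\label{eq:HW}
\log\E e^{z(\xi^{\mathsf T}A\xi-\E\xi^{\mathsf T}A\xi)}\le Cz^2\sigma^4\operatorname{tr}A^2\qquad\text{for }|z|\le c/(\sigma^2\|A\|).
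\end{equation}

\begin{proposition}[decoupling]\label{pr:dec}
Let $\varrho_1,\varrho_2$ be Schwartz functions, let $v^1,v^2$ be configurations, and let $A\ge0$ be a function of $L_N$. Then
\begin{equation}\label{eq:dec1}
|\E\langle1,f^{\varrho_1}(v^1)\rangle|\le C\sqrt{\I(v^1)},
\end{equation}
and, with $\I=\I(v^1)+\I(v^2)$,
\begin{multline}\label{eq:dec2}
\big|\E\langle f^{\varrho_1}(v^1),Af^{\varrho_2}(v^2)\rangle-A_{00}\,\E\langle1,C_{\varrho_1,\varrho_2}(v^1-v^2)\rangle\big|\\
\le C\big(\|A\|\,\I+\sqrt{A_{00}\|A\|\,\I}\,\big).
\end{multline}
The constant $C$ depends only on $\Lambda$, $\varrho_1$ and $\varrho_2$. In particular,
\begin{equation}\label{eq:dec3}
\E\langle f^{\varrho_1}(v^1),Af^{\varrho_1}(v^1)\rangle\le C\big(A_{00}+\|A\|\,\I(v^1)\big).
\end{equation}
\end{proposition}
\begin{proof}
We blur the configurations and compare them with independent ones.

\step1 \emph{Deconvolution.} For $j=1,2$, let $Z^j$ be centered Gaussian with covariance $K/G_N$, and let $\gamma_j$ have density $\gamma e^{-\gamma}$ on $(0,\infty)$. These four variables and $\omega$ are independent. Set $Y^j=v^j+\sqrt{\gamma_j}\,Z^j$.

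Each $Z^j_x$ has variance one, so $\sqrt{\gamma_j}Z^j_x$ has the characteristic function $(1+z^2/2)^{-2}$. Therefore $\varrho_j^\sharp=(1-\frac12\partial^2)^2\varrho_j$ satisfies $\E\varrho_j^\sharp(h+\sqrt{\gamma_j}Z^j_x)=\varrho_j(h)$ for all $h$. Put $\xi^j=f^{\varrho_j^\sharp}(Y^j)$ and $C^\sharp=C_{\varrho_1^\sharp,\varrho_2^\sharp}$. By \eqref{eq:frho} and Fubini's theorem,
\begin{equation}\label{eq:deconv}
\E[\xi^j\,|\,\omega]=f^{\varrho_j}(v^j),\qquad \E[C^\sharp(Y^1-Y^2)\,|\,\omega]=C_{\varrho_1,\varrho_2}(v^1-v^2).
\end{equation}
Moreover, $\xi^1$ and $\xi^2$ are independent given $\omega$.

\step2 \emph{Entropy.} Let $\mathsf P$ be the law of $(\omega,\gamma_1,\gamma_2,Y^1,Y^2)$, and put $\sigma_k^{-2}=G_N(\lambda_k+m)$. We define $\mathsf Q$ as follows. The law of $(\omega,\gamma_1,\gamma_2)$ is unchanged. Given these variables, the $\hat Y^j_k$ are independent Gaussians with mean $\E\hat v^j_k$ and variance $\gamma_j\sigma_k^2+\Var\hat v^j_k$. Under $\mathsf Q$, the pair $(Y^1,Y^2)$ is independent of $\omega$.

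The formula for the relative entropy of two Gaussians gives
\[
H(\mathsf P|\mathsf Q)=\frac12\sum_{j,k}\E\log\Big(1+\frac{\Var\hat v^j_k}{\gamma_j\sigma_k^2}\Big)\le2n\,\I .
\]
Here we used $\log(1+y/\gamma)\le(1+1/\gamma)\log(1+y)$ and $\E\gamma_j^{-1}=1$.

\step3 \emph{Linear estimate.} Under $\mathsf Q$ and given $(Y^1,Y^2)$, the pairs $(\xi^1_x,\xi^2_x)$ are independent and centered, and they satisfy \eqref{eq:subg} with the kernels $\varrho_j^\sharp$. Take $v^2=0$ and apply \eqref{eq:DV} to $X=\pm zn\langle1,\xi^1\rangle$, where $z>0$. By \eqref{eq:deconv},
\[
|\E\langle1,f^{\varrho_1}(v^1)\rangle|\le2\I(v^1)/z+Cz .
\]
Optimizing in $z$ gives \eqref{eq:dec1}.

\step4 \emph{Bilinear estimate.} Let $D=\langle\xi^1,A\xi^2\rangle-A_{00}\langle1,C^\sharp(Y^1-Y^2)\rangle$. By \eqref{eq:deconv}, the left-hand side of \eqref{eq:dec2} is $|\E_{\mathsf P}D|$. By \eqref{eq:cov}, $D$ is centered under $\mathsf Q$ given $(Y^1,Y^2)$.

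Polarization, the Cauchy--Schwarz inequality, and \eqref{eq:HW} for $\xi^1\pm\xi^2$ yield
\[
\log\E_{\mathsf Q}e^{\pm znD}\le Cz^2\operatorname{tr}A^2\le Cz^2nA_{00}\|A\|\qquad\text{for }0<z\le c/\|A\| .
\]
Hence $|\E_{\mathsf P}D|\le2\I/z+CzA_{00}\|A\|$ for these $z$, and optimizing gives \eqref{eq:dec2}. Estimate \eqref{eq:dec3} is the case $\varrho_2=\varrho_1$, $v^2=v^1$.
\end{proof}

\section{The mean pinning force}\label{sec:force}

Let $u$ be the minimal solution of \eqref{eq:conf} on $[0,T]$. We write $\Eb=T^{-1}\int_0^T\E(\cdot)\,dt$ and define the mean velocity $v_T=(\E u_0(T)-a)/T$. Since $\E(Lu)_0=0$ by translation invariance, \eqref{eq:lin} gives the balance of forces
\begin{equation}\label{eq:balance}
v_T+\mu\,\Eb u_0=F+\eps\,\Eb\phi_0+\Eb r_0 .
\end{equation}
Our goal is to compute $\Eb\phi_0$. Throughout this section we assume that
\begin{equation}\label{eq:standing}
0\le\mu\le\eps^2,\qquad T\ge\eps^{-2},\qquad \Eb r_0^2\le\eps^6 .
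\end{equation}
No constant below depends on $F$, $a$, $\mu$ or $T$.

\subsection{Periodization}\label{sub:per}

Let $M\ge\max\{1,1/G(1)\}$ be a parameter, and set $m=M\eps^2g$ and $\beta=\beta(m)$. By Lemma~\ref{le:slow}, we may take $\eps$ so small, depending on $M$, that
\begin{equation}\label{eq:small}
\eps^2\le m\le1,\qquad |G(m)/g-1|\le1/(2M),\qquad \beta\le\eps^2g^2/M .
\end{equation}
We restrict $u$ to $\mathbb T$. There it solves
\begin{equation}\label{eq:torus}
\dot u+(L_N+\mu)u=F+\eps\psi,\qquad \psi=\phi+r^N/\eps,\qquad r^N=r+L_Nu-Lu .
\end{equation}
For $x\in\mathbb T$, the norm of $(L_Nu-Lu)_x$ in $L^2(\mathbb P)$ is at most $2(\E u_0^2)^{1/2}\sum_{y:\,x+y\notin\mathbb T}J_y$. Its mean square over $\mathbb T\times[0,T]$ therefore tends to zero as $N\to\infty$.

Put $y_k=m/(\lambda_k+1/T)$. Since Riemann sums of continuous functions converge, we can fix $N$ so large that
\begin{equation}\label{eq:N}
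\begin{gathered}
|G_N/g-1|\le1/M,\qquad m^2B_N\le2\beta,\\
\frac1n\sum_k\log(1+y_k^2)\le2\beta,\qquad \Eb\langle r^N,r^N\rangle\le2\eps^6 .
\end{gathered}
\end{equation}
For $A\ge0$ we write $\|\xi\|_A^2=\Eb\langle\xi,A\xi\rangle$. Since $\eps^4\le m^2\lesssim\beta$, we have
\begin{equation}\label{eq:err}
\|\psi-\phi\|_K^2\le2\eps^4/m\lesssim\beta/m\le g/M,\qquad \eps^2B_N\le2/M .
\end{equation}

\subsection{A priori estimates}

We separate from $u$ its response to the recent forces. With $P_\tau=e^{-\tau L_N}$, set
\[
\mathcal K\xi(t)=\int_0^te^{-m\tau}P_\tau\,\xi(t-\tau)\,d\tau,\qquad w=\eps\,\mathcal K\psi,\qquad u^\theta=u-\theta w,
\]
for $0\le\theta\le1$. Young's inequality for convolutions, applied to each mode, gives
\begin{equation}\label{eq:young}
|\Eb\langle\xi,\mathcal K\zeta\rangle|\le\|\xi\|_K\|\zeta\|_K,\qquad \Eb\langle w,w\rangle\le\eps^2\|\psi\|_K^2/m .
\end{equation}
We denote by $\Ib(u^\theta)$ the average of $\I(u^\theta(t))$ over $[0,T]$. We also introduce the finite number
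\[
\J=\beta+e^2\eps^2G_N\|\psi\|_K^2 .
\]

\begin{lemma}[information of the front]\label{le:info}
For $0\le\theta\le1$ we have $\Ib(u^\theta)\le\J$. Moreover,
\begin{equation}\label{eq:info1}
\Ib(u^1)\le\beta+e^2\eps^2G_N\|\psi\|^2_{m^2K^3}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:torus}, $\hat u^\theta_k$ is a deterministic function plus the convolution of $\eps\hat\psi_k$ with $e^{-\lambda_k\tau}(e^{-\mu\tau}-\theta e^{-m\tau})$. On $[0,T]$, this kernel is nonnegative and at most $e\cdot e^{-(\lambda_k+1/T)\tau}(1-\theta e^{-m\tau})$. Its norm in $L^1(0,T)$ is thus at most $e(1+y_k)/(\lambda_k+m)$. If $\theta=1$, it is at most $e\,y_k/(\lambda_k+m)$.

Let $X_k=e^2\eps^2G_N\,\Eb\hat\psi_k^2/(\lambda_k+m)$. Young's inequality and the concavity of the logarithm give
\[
\Ib(u^\theta)\le\frac1{2n}\sum_k\log\big(1+(1+y_k)^2X_k\big),\qquad \Ib(u^1)\le\frac1{2n}\sum_k\log\big(1+y_k^2X_k\big).
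\]
We now use the elementary bounds
\begin{align*}
\log\big(1+(1+y)^2X\big)&\le\log(1+y^2)+2X,\\
\log(1+y^2X)&\le\log(1+y^2)+\frac{y^2}{1+y^2}X,
\end{align*}
together with $y_k^2/(1+y_k^2)\le2m^2/(\lambda_k+m)^2$. Both assertions follow from \eqref{eq:N}.
\end{proof}

The force bounds the information by Lemma~\ref{le:info}, and the information bounds the force by Proposition~\ref{pr:dec}. The choice of $m$ closes this loop.

\begin{proposition}[a priori estimates]\label{pr:apriori}
There is $M_0$, depending only on the data, such that for $M\ge M_0$
\begin{equation}\label{eq:apriori}
\J\lesssim\eps^2g^2,\qquad \Ib(u^1)\lesssim\frac{\eps^2g^2}M,\qquad \Eb\langle w,w\rangle\lesssim\frac1M,\qquad \Eb\phi_0^2\lesssim1 .
\end{equation}
The hidden constants do not depend on $M$.
\end{proposition}
\begin{proof}
Let $A\ge0$ be a function of $L_N$. By Lemma~\ref{le:pred}, $\phi$ and $f^\rho(u)-\phi$ are orthogonal for $\|\cdot\|_A$. Hence \eqref{eq:dec3} and Lemma~\ref{le:info} give
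\begin{equation}\label{eq:phiA}
\|\phi\|_A^2\le\|f^\rho(u)\|_A^2\lesssim A_{00}+\|A\|\,\J .
\end{equation}
If $A\le K$, then \eqref{eq:err} and $\beta\le\J$ imply
\begin{equation}\label{eq:psiA}
\|\psi\|_A^2\lesssim A_{00}+\J/m .
\end{equation}
Taking $A=K$ in the definition of $\J$, we find
\[
\J\le\beta+C\eps^2g\,(g+\J/m)\le C\eps^2g^2+C\J/M .
\]
For $M$ large, the last term can be absorbed. This proves the first bound in \eqref{eq:apriori}, and also $\J/m\lesssim g/M$ and $\|\psi\|_K^2\lesssim g$. The third bound then follows from \eqref{eq:young}.

Next we take $A=m^2K^3\le K$, for which $A_{00}\le mB_N\le2\J/m$. Then \eqref{eq:psiA} gives $\|\psi\|_A^2\lesssim g/M$, and the second bound follows from \eqref{eq:info1} and \eqref{eq:small}. The last bound is \eqref{eq:phiA} with $A$ equal to the identity.
\end{proof}

\subsection{Asymptotics}

We can now justify the first order term of \eqref{eq:formal} at small velocities.

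\begin{theorem}[mean pinning force]\label{th:force}
For every $\eta>0$ there is $\eps_0>0$, depending only on $\eta$ and the data, with the following property. If $\eps<\eps_0$ and \eqref{eq:standing} holds, then $\Eb\phi_0^2\lesssim1$ and
\begin{equation}\label{eq:force}
\big|\eps\,\Eb\phi_0+\kappa\eps^2g\big|\le\eta\,(\eps^2g+v_T).
\end{equation}
\end{theorem}
\begin{proof}
Let $\delta\in(0,1)$. Multiplying $\rho$ by a cutoff, we obtain a Schwartz function $\rho_\delta$ that equals $\rho$ on $[0,\infty)$ and satisfies $\|\rho_\delta\|_{L^2(-\infty,0)}\le\delta$. Let $M\ge M_0$, and choose $\eps$ and $N$ as in \S\ref{sub:per}. We denote by $C_\delta$ constants that depend on $\delta$ and the data only.

\step1 \emph{Expansion.} By Lemma~\ref{le:pred} and the fundamental theorem of calculus,
\begin{equation}\label{eq:expand}
\Eb\phi_0=\Eb\langle1,f^\rho(u)\rangle=\Eb\langle1,f^\rho(u^1)\rangle+\eps\int_0^1\Eb\langle f^{\rho'}(u^\theta),\mathcal K\psi\rangle\,d\theta .
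\end{equation}
In view of \eqref{eq:dec1} and \eqref{eq:apriori}, the first term on the right is $O(\eps gM^{-1/2})$.

\step2 \emph{Smoothing.} Estimate \eqref{eq:dec3} gives $\|f^{\rho'}(u^\theta)\|_K^2\lesssim G_N+\J/m\lesssim g$. Lemma~\ref{le:pred} gives $\|\phi-f^{\rho_\delta}(u)\|_K^2\le\Lambda\delta^2G_N$. Using \eqref{eq:err} and \eqref{eq:young}, we may therefore replace $\psi$ by $f^{\rho_\delta}(u)$ in the integrand of \eqref{eq:expand}, with an error $O(g(\delta+M^{-1/2}))$. The new integrand is
\[
S_\theta=\int_0^Te^{-m\tau}\,\frac1T\int_\tau^T\E\big\langle f^{\rho'}(u^\theta(t)),P_\tau f^{\rho_\delta}(u(t-\tau))\big\rangle\,dt\,d\tau .
\]

\step3 \emph{Decoupling.} Let $p^N_\tau=(P_\tau)_{00}$, so that
\[
\int_0^\infty e^{-m\tau}p^N_\tau\,d\tau=G_N,\qquad \int_0^\infty\tau e^{-m\tau}p^N_\tau\,d\tau=B_N .
\]
We apply \eqref{eq:dec2} with $A=P_\tau$, whose norm is one. Writing $c=C_{\rho',\rho_\delta}$, we find that $S_\theta$ equals
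\[
S_\theta'=\int_0^Te^{-m\tau}p^N_\tau\,\frac1T\int_\tau^T\E\big\langle1,c\big(u^\theta(t)-u(t-\tau)\big)\big\rangle\,dt\,d\tau
\]
up to an error. By Lemma~\ref{le:info} and the Cauchy--Schwarz inequality, this error is at most
\[
C_\delta\int_0^\infty e^{-m\tau}\Big(\J+\sqrt{p^N_\tau\J}\Big)d\tau\le C_\delta\Big(\frac{\J}m+\sqrt{\frac{G_N\J}m}\Big)\le C_\delta\,gM^{-1/2}.
\]

\step4 \emph{Evaluation.} By \eqref{eq:kappa} we have $c(0)=-\kappa+O(\delta)$. Moreover, $|c'|\le\|\rho''\|_{L^2}\|\rho_\delta\|_{L^2}\lesssim1$. Since $u$ is nondecreasing,
\[
|u^\theta(t)-u(t-\tau)|\le|w(t)|+u(t)-u(t-\tau)
\]
and
\[
\frac1T\int_\tau^T\E\big(u_0(t)-u_0(t-\tau)\big)\,dt\le\tau v_T .
\]
We also have $0\le G_N-\int_0^Te^{-m\tau}p^N_\tau(1-\tau/T)\,d\tau\le B_N/T$. Together with the bound for $w$ in \eqref{eq:apriori}, these facts give
\[
S'_\theta=-\kappa G_N+O\big(g(\delta+M^{-1/2})+B_N/T+B_Nv_T\big).
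\]
Finally we use $T\ge\eps^{-2}$, \eqref{eq:N} and \eqref{eq:err}, and collect the four steps:
\[
\big|\eps\,\Eb\phi_0+\kappa\eps^2g\big|\le\big(C\delta+C_\delta M^{-1/2}\big)\eps^2g+Cv_T/M .
\]
It remains to choose first $\delta$, then $M$, and then $\eps_0$ so that \eqref{eq:small} holds.
\end{proof}

\section{Threshold and velocity for $d\ge2s$}\label{sec:main}

We now apply Theorem~\ref{th:force} twice. The free front gives the lower bound for $F_c$, and a weakly confined front gives the upper bound.

\begin{theorem}[depinning threshold]\label{th:main}
Let $L$ satisfy \eqref{eq:L}, and let $f$ be as in \S\ref{sub:force}. Then
\[
\lim_{\eps\downarrow0}\frac{F_c(\eps)}{\eps^2G(\eps^2)}=\kappa=-\Delta'(0^+).
\]
\end{theorem}
\begin{proof}
Fix $\eta\in(0,\frac12)$. Let $\eps<\eps_0$ be so small that $\eps^3\le\eta\eps^2g$. Whenever \eqref{eq:standing} holds, \eqref{eq:balance} and \eqref{eq:force} give
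\begin{equation}\label{eq:final}
\big|v_T+\mu\,\Eb u_0-F+\kappa\eps^2g\big|\le2\eta\eps^2g+\eta v_T .
\end{equation}

\step1 \emph{Lower bound.} Let $\mu=a=0$, and suppose that $F\ge0$ is not pinned. By Proposition~\ref{pr:dich}, $\mathbb P(u_0(t)=0)\to0$. Then \eqref{eq:r} and dominated convergence give $\E r_0(t)^2\to0$. Hence \eqref{eq:standing} holds for all large $T$. As $v_T\ge0$, estimate \eqref{eq:final} implies $F\ge(\kappa-2\eta)\eps^2g$. Thus $F_c\ge(\kappa-2\eta)\eps^2g$.

\step2 \emph{A confined front.} Let $F=(\kappa+3\eta)\eps^2g$. Choose $R>0$ such that $\E[|f(0)|-R]_+^2\le\eps^6$. For $0<\mu\le\eps^2$, let $u$ solve \eqref{eq:conf} with $a=-R/\mu$. By \eqref{eq:r}, condition \eqref{eq:standing} holds for every $T\ge\eps^{-2}$.

The function $z=u-a\ge0$ satisfies $\dot z+(L+\mu)z=F+R+\eps\phi+r$ and $z(0)=0$. We multiply by $z_0$ and average. Since $\E z_0(Lz)_0\ge0$ and $\Eb\phi_0^2\lesssim1$, this gives
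\[
\mu\,(\Eb z_0^2)^{1/2}\le F+R+C .
\]
As $z$ is nondecreasing in time, $U^\mu=\lim_{t\to\infty}u_0(t)$ exists in $L^2(\mathbb P)$, and $\mu U^\mu$ is bounded in $L^2(\mathbb P)$ uniformly in $\mu$. In particular, $v_T\to0$ and $\Eb u_0\to\E U^\mu$ as $T\to\infty$. Now \eqref{eq:final} yields
\begin{equation}\label{eq:escape}
\E[\mu U^\mu]\ge\eta\eps^2g\qquad\forall\mu\in(0,\eps^2].
\end{equation}

\step3 \emph{Upper bound.} Suppose that this $F$ is pinned, and let $b$ be the least barrier. Lemma~\ref{le:min} gives $U^\mu\le b_0<\infty$, so $[\mu U^\mu]_+\to0$ almost surely as $\mu\downarrow0$. By the $L^2$ bound, the convergence also holds in $L^1$, which contradicts \eqref{eq:escape}. Hence $F$ is not pinned, and $F_c\le(\kappa+3\eta)\eps^2g$.
\end{proof}

The same estimates determine the velocity. Note that, by the ergodic theorem, $\E u_0(T)$ is almost surely the spatial average of the height.

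\begin{theorem}[dry friction law]\label{th:vel}
Under the assumptions of Theorem~\ref{th:main}, for every $\eta>0$ and all sufficiently small $\eps$, the minimal solution of \eqref{eq:main} satisfies
\[
\limsup_{T\to\infty}\Big|\frac{\E u_0(T)}T-\big(F-\kappa\eps^2g\big)_+\Big|\le\eta\,(F+\eps^2g)\qquad\forall F\ge0 .
\]
\end{theorem}
\begin{proof}
It suffices to prove the bound with $C\eta$ in place of $\eta$, for $\eta<\frac12$. If $F$ is not pinned, then \eqref{eq:final} holds with $\mu=0$ for all large $T$. It implies $v_T\le2F+2\eps^2g$, and then
\[
|v_T-(F-\kappa\eps^2g)_+|\le|v_T-F+\kappa\eps^2g|\le4\eta\,(F+\eps^2g).
\]
If $F$ is pinned, then $F<F_1=(\kappa+3\eta)\eps^2g$, and $F_1$ is not pinned. Since $u$ is nondecreasing in $F$, the first case gives $0\le v_T(F)\le v_T(F_1)\lesssim\eta\eps^2g$ for large $T$. Finally, $(F-\kappa\eps^2g)_+\le3\eta\eps^2g$.
\end{proof}

\begin{corollary}[explicit thresholds]
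Let $\kappa>0$. The following hold as $\eps\downarrow0$.
\begin{enumerate}
\item Let $d=1$ and $\lambda(k)\sim|k|$ as $k\to0$. This includes $L=(-\Delta_\Z)^{1/2}$ and the crack kernel $J_y=1/(\pi y^2)$. Then
\[
F_c\sim\frac{2\kappa}\pi\,\eps^2\log\frac1\eps .
\]
\item If $d=2$ and $L=-\Delta_{\Z^2}$, then $F_c\sim\frac{\kappa}{2\pi}\eps^2\log\frac1\eps$.
\item If $d>2s$, then $F_c\sim\kappa\eps^2\fint\lambda(k)^{-1}dk$.
\end{enumerate}
\end{corollary}
\begin{proof}
As $m\downarrow0$, we have $G(m)\sim\frac1\pi\log\frac1m$ in the first case, $G(m)\sim\frac1{4\pi}\log\frac1m$ in the second, and $G(m)\to G(0)<\infty$ in the third. The claims follow from Theorem~\ref{th:main}.
\end{proof}

\begin{remark}[cases not settled]
If $\rho(0)=0$, then $f$ is differentiable, and Theorem~\ref{th:main} gives only the upper bound $F_c=o(\eps^2G(\eps^2))$. We make no claim for $d<2s$, where Lemma~\ref{le:slow} fails, or for forces with jumps. Theorem~\ref{th:vel} gives a positive mean speed for $F\ge(1+\eta)F_c$ when $\kappa>0$ and $\eps$ is small in terms of $\eta$. It does not describe the critical window $F-F_c=o(F_c)$.
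\end{remark}

\end{document}
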